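# Finite-Time Implosion for the Two-Dimensional Full Compressible Navier-Stokes Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the full compressible Navier-Stokes equations in $\mathbb R^2$ can blow up in finite time, with constant shear viscosity, no external force, and no vacuum. The result holds for every adiabatic exponent $1<\gamma<2$. The bulk viscosity and the heat conductivity may be zero, or positive integer powers of the temperature. The initial data are radially symmetric and constant outside a disc, and the temperature is positive except at the origin. The central density grows like $(T_*-t)^{-2/\gamma}$, while the velocity and the temperature stay bounded. The proof uses a non-isentropic Euler collapse whose Reynolds number diverges in two dimensions. In the mass coordinate this collapse is a supersonic front, so one weighted energy estimate controls all perturbations apart from finitely many Taylor coefficients at the origin.

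## 1. Introduction

A viscous polytropic gas in the plane obeys
$$
\begin{cases}
\partial_t\rho+\operatorname{div}(\rho\boldsymbol U)=0,\\
\rho(\partial_t+\boldsymbol U\cdot\nabla)\boldsymbol U+\nabla P=\operatorname{div}\mathbb S,\\
\rho(\partial_t+\boldsymbol U\cdot\nabla)e+P\operatorname{div}\boldsymbol U=\mathbb S:\nabla\boldsymbol U+\operatorname{div}(\kappa\nabla e).
\end{cases}\tag{1.1}
$$
Here $\rho$ is the density, $\boldsymbol U$ the velocity, and $e$ the specific internal energy, which is proportional to the temperature. The pressure and the viscous stress are
$$
P=(\gamma-1)\rho e,\qquad \mathbb S=\mu\big(\nabla\boldsymbol U+\nabla\boldsymbol U^\top\big)+(\zeta-\mu)\operatorname{div}\boldsymbol U\,\mathbb I_2 .
$$
We assume that the shear viscosity $\mu>0$ is constant, and that the bulk viscosity and the conductivity are
$$
\zeta=\zeta_0e^{a},\qquad \kappa=\kappa_0e^{b},\qquad \zeta_0,\kappa_0\ge0,\quad a,b\in\{1,2,\dots\}.\tag{1.2}
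$$
The choice $\zeta_0=\kappa_0=0$ gives the constant-coefficient system for a non-conducting gas under Stokes' hypothesis. The choice $b=3$ gives the radiative conduction law. We study radially symmetric flows
$$
(\rho,\boldsymbol U,e)(\boldsymbol x,t)=\Big(\rho(r,t),\,u(r,t)\frac{\boldsymbol x}{r},\,e(r,t)\Big),\qquad r=|\boldsymbol x|.
$$

In one dimension, large smooth solutions with constant positive coefficients are global by Kazhikhov-Shelukhin [9]. For symmetric flows in higher dimensions, Hoff [7], Hoff-Jenssen [8], and Chen-Huang-Zhu [2] constructed global weak solutions with large data. Their estimates control the flow away from the center and leave open whether singularities form there.

In three dimensions they do. Merle-Raphaël-Rodnianski-Szeftel [13] constructed imploding solutions of the barotropic system; see also [1, 14], and [3] for density-dependent viscosity. Gu-Huang [6] recently treated the three-dimensional heat-conducting system. These works perturb isentropic self-similar Euler flows whose Reynolds number diverges during the collapse. For the two-dimensional isentropic profiles of [13] the Reynolds number tends to zero instead, so the argument gives nothing in the plane.

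The two-dimensional results known to us are of two kinds. Global regularity holds for large data when a viscosity depends suitably on the density [4, 11, 15]. Breakdown is known when the initial density vanishes on an open set [12, 16, 17]. To our knowledge, no blow-up has been established for an unforced viscous polytropic gas in the plane, with constant shear viscosity, from smooth data of finite relative energy and positive density. This paper provides one.

The mechanism is an entropy gradient. Chen-Shkoller-Vicol [5] discovered smooth non-isentropic Euler implosions with explicit similarity exponents. Near the center these resemble the homogeneous compressions used by Kidder [10]. The profiles below are of that type, and the idea of using them is due to [5]; we derive what we need from scratch. Our observation is that, for $\gamma<2$, the profiles of high index have diverging Reynolds number even in the plane. The scheme of a high-order energy estimate followed by a topological choice of finitely many parameters goes back to [13, 1].

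The paper is organized as follows. Section 2 states the main theorem. Section 3 reformulates the equations and constructs the approximate solution. Section 4 proves the a-priori estimates, and Section 5 proves the theorem. Local solvability is treated in Appendix A.

## 2. Imploding Solutions and Main Theorem

We write $A\approx B$ when $C^{-1}B\le A\le CB$ for a constant $C$ independent of space and time.

**Theorem 2.1 (Main Theorem).** *Let $1<\gamma<2$ and $\mu>0$, and assume* (1.2). *There exist $T_*>0$, an exponent $h\in(1,\frac12+\frac1\gamma)$, and radially symmetric data with*
$$
(\rho_0-1,\boldsymbol U_0,e_0-1)\in C_c^\infty(\mathbb R^2),\qquad \inf\rho_0>0,\qquad e_0(\boldsymbol x)>0\ \text{ for }\boldsymbol x\neq0,\qquad e_0(0)=0,
$$
*for which* (1.1) *has a smooth solution on $\mathbb R^2\times[0,T_*)$ with $(\rho-1,\boldsymbol U,e-1)\in C([0,T_*);H^k)$ for all $k$, and the following hold.*

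(i) *For some $C_1>0$, as $t\nearrow T_*$,*
$$
(T_*-t)^{2/\gamma}\rho(0,t)\to C_1,\qquad (T_*-t)\operatorname{div}\boldsymbol U(0,t)\to-\frac2\gamma .
$$

(ii) *For $|\boldsymbol x|\le1$, with $\mathsf d=T_*-t+|\boldsymbol x|^{1/h}$,*
$$
\rho\approx \mathsf d^{-2/\gamma},\qquad e\approx\frac{|\boldsymbol x|^2}{\mathsf d^2},\qquad |\boldsymbol U|\le C\frac{|\boldsymbol x|}{\mathsf d}.
$$

(iii) *The functions $\boldsymbol U$, $e$, and $1/\rho$ are bounded on $\mathbb R^2\times[0,T_*)$, and $\rho$ is bounded for $|\boldsymbol x|\geq1$.*

**Remark 2.1.** The theorem includes $\gamma=\frac75$ and $\gamma=\frac53$. By (ii), the maximum of the pressure diverges as well.

**Remark 2.2.** The proof requires the temperature to vanish at the origin, and $\zeta$ and $\kappa$ to vanish at zero temperature. It therefore does not settle the two-dimensional problem in the setting of [2], where $\kappa$ is a positive constant and $e_0$ is bounded below. It does show that two-dimensional geometry, positive density, and a constant shear viscosity are not enough to prevent implosion.

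## 3. Main Strategy and Reformulation

### 3.1. Main strategy

If $(\rho,\boldsymbol U,e)$ solves (1.1) with coefficients $\varepsilon(\mu,\zeta,\kappa)$, then for any $A>0$,
$$
(A\rho,\boldsymbol U,e)(A\varepsilon\boldsymbol x,A\varepsilon t)\tag{3.1}
$$
solves (1.1) itself. We may therefore multiply the transport coefficients by a small $\varepsilon$ and use any far-field density. The proof has three steps.

(I) We construct an Euler collapse that travels supersonically through the mass coordinate, and join it to a constant state.

(II) We bound the Navier-Stokes perturbation by its Taylor coefficients at the origin, up to a fixed order.

(III) We choose the initial values of these coefficients so that they decay.

### 3.2. Reformulation in the Lagrangian coordinates

Let $x=\int_0^r\rho\,r'\,dr'$ be the mass coordinate. From now on, time derivatives are taken at fixed $x$. Set
$$
\mathcal D=x\partial_x,\qquad v=\frac1\rho,\qquad q=\frac ur,\qquad p=\frac Px,\qquad f=\log\frac{r^2}{2x},\qquad J=v\exp(-f).
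$$
Since $\partial_x(r^2/2)=v$, we have
$$
J=1+\mathcal Df.\tag{3.2}
$$
Moreover $\partial_ru-q=2\mathcal Dq/J$, and $D:=\operatorname{div}\boldsymbol U=2q+2\mathcal Dq/J$. The equations become $f_t=2q$, $(\log v)_t=D$, and
$$
q_t+q^2=\partial_x\big(\varepsilon(\mu+\zeta)D-P\big),
$$
$$
e_t+PvD=\varepsilon v\Big(\frac{4\mu(\mathcal Dq)^2}{J^2}+\zeta D^2\Big)+\varepsilon\,\partial_x\Big(\frac{2\kappa x\,e_x}{J}\Big).
$$
We use the unknown $W=(q,\pi,s,f)$, where $\pi=\log p$ and $s=\log(pv^\gamma)$. The quantities $p$, $v$, $J$, and
$$
z:=\log\frac ex=\frac{(\gamma-1)\pi+s}{\gamma}-\log(\gamma-1)
$$
are smooth functions of $W$.

Regard functions of $x$ as radial functions of $\xi\in\mathbb R^4$, with $x=|\xi|^2$. Then
$$
\mathcal D=\tfrac12\xi\cdot\nabla,\qquad \Delta=4(x\partial_x^2+2\partial_x),\qquad \nabla g_1\cdot\nabla g_2=4x\,\partial_xg_1\,\partial_xg_2 .
$$
Using (3.2) in the form $4(J-1)q_x=\nabla f\cdot\nabla q$, we obtain
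$$
\begin{cases}
q_t+p\,\mathcal D\pi+q^2+p=\varepsilon F,\\
\pi_t+\dfrac{2\gamma}{J}\mathcal Dq+2\gamma q=\varepsilon H,\\
s_t=\varepsilon H,\qquad f_t=2q.
\end{cases}\tag{3.3}
$$
Here $H=H_1+H_2$, and
$$
F=\frac{\mu+\zeta}{2J}\big(\Delta q+\nabla(f-\log J)\cdot\nabla q\big)+a\zeta_0x^{a-1}\exp(az)(1+\mathcal Dz)D,
$$
$$
H_1=\frac{(\gamma-1)\mu|\nabla q|^2}{pJ^2}+\zeta_0e^{a-1}vD^2,\qquad H_2=k\,\mathcal DZ+(b+1)kJZ^2,
$$
$$
k=2\kappa_0x^{b-1}\exp(bz),\qquad Z=\frac{1+\mathcal Dz}{J}.
$$
All coefficients are smooth at $\xi=0$. This is where we use the form of $\mathbb S$ and assumption (1.2).

Conversely, (3.3) implies $J_t=2\mathcal Dq=\mathcal Df_t$, so (3.2) is propagated in time. A smooth radial solution of (3.2)-(3.3) gives a smooth solution of (1.1), with coefficients $\varepsilon(\mu,\zeta,\kappa)$, through $r=(2x\exp f)^{1/2}$. Indeed, $r/\sqrt x$ is a smooth positive function of $x$, and $\partial_xr>0$ because $J>0$.

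Write the left-hand side of (3.3) as $W_t+A(W)\mathcal DW$ plus terms without derivatives. Define
$$
S=\operatorname{diag}\Big(\frac1p,\ \frac{J}{2\gamma},\ \frac{J}{2\gamma(\gamma-1)},\ 1\Big).
$$
Then $\Sigma:=SA$ is a constant symmetric matrix, and
$$
\langle\Sigma w,w\rangle=2w_1w_2,\qquad |\langle\Sigma w,w\rangle|\le c\,\langle Sw,w\rangle,\qquad c:=\sqrt{2\gamma p/J}.\tag{3.4}
$$
The quantity $c$ is the sound speed in the variable $\log x$.

### 3.3. The inviscid collapse

Set $c_0=\sqrt{2(1-1/\gamma)}$. **The assumption $\gamma<2$ is exactly the condition $c_0<1$.** For an integer $N\geq1$, let $m>0$ solve
$$
mN\Big(mN+1-\frac2\gamma\Big)=c_0^2(N+1)^2.\tag{3.5}
$$
At $m=c_0$ the left-hand side is smaller than the right-hand side, so $m>c_0$. Also $m\to c_0$ as $N\to\infty$. Fix $N$ so large that
$$
c_0<m<1.\tag{3.6}
$$
The first inequality will make the collapse supersonic, and the second will make its Reynolds number diverge.

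With $X=x/(T-t)^m$, we seek a solution of (3.2)-(3.3) with $\varepsilon=0$ in the form
$$
q=-\frac{\alpha(X)}{T-t},\qquad p=\frac{Q(X)}{\gamma(T-t)^2},\qquad f=\frac2\gamma\log(T-t)+\int_0^X\frac{J-1}{X'}\,dX',\tag{3.7}
$$
where $J=1+\frac2m(\frac1\gamma-\alpha)$. The equation $f_t=2q$ then holds. With a dot denoting $d/d\log X$, the remaining equations reduce to
$$
m\dot\alpha=\alpha^2-\alpha+\frac{Q+\dot Q}{\gamma},\qquad m\dot Q=2\gamma Q\Big(\alpha-\frac1\gamma+\frac{\dot\alpha}{J}\Big).\tag{3.8}
$$

**Lemma 3.1.** *System* (3.8) *has a solution, smooth in $X\in[0,\infty)$, such that $\alpha(0)=1/\gamma$, $-1\le\alpha\le1/\gamma$, $Q>0$, and*
$$
2Q/J\le c_0^2 .\tag{3.9}
$$
*For $X\ge1$ and $j\geq0$, it satisfies $|\mathcal D^j\alpha|\le C_jX^{-1/m}$, $Q\approx X^{-2/m}$, and $|\mathcal D^{j+1}\log Q|\le C_j$.*

*Proof.* Eliminating $\dot Q$ gives
$$
\Big(m-\frac{2Q}{mJ}\Big)\dot\alpha=\alpha^2-\alpha+\frac Q\gamma-Q(J-1).\tag{3.10}
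$$
The point $(\alpha,Q)=(1/\gamma,Q_0)$, with $Q_0=c_0^2/2$, is an equilibrium. By (3.6) the vector field is analytic near it. Its eigenvalues $\lambda$ solve
$$
m\lambda\Big(m\lambda+1-\frac2\gamma\Big)=c_0^2(\lambda+1)^2 .
$$
One root is $N$, and the product of the roots is $-c_0^2/(m^2-c_0^2)<0$. So the equilibrium is a saddle, and its unstable manifold has an analytic parametrization by $X^N$. The unstable eigenvector has a nonzero $\alpha$-component, by the second equation of (3.8). Choose the branch on which $\alpha<1/\gamma$ initially.

As long as $\alpha<1/\gamma$, we have $J>1$ and
$$
\frac{d}{d\log X}\log(QJ^\gamma)=\frac{2\gamma}{m}\Big(\alpha-\frac1\gamma\Big)<0.\tag{3.11}
$$
Hence $QJ^\gamma<Q_0$. This gives (3.9) and bounds the coefficient of $\dot\alpha$ in (3.10) away from zero.

At $\alpha=1/\gamma$, the right-hand side of (3.10) equals $(Q-Q_0)/\gamma<0$. At $\alpha=-1$, it is at least $2-Q_0>0$. The orbit therefore reaches neither value, and it exists for all $X$.

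Suppose that $QJ^\gamma$ has a positive limit. By (3.11), $1/\gamma-\alpha$ is integrable in $\log X$, and it has bounded derivative, so $\alpha\to1/\gamma$. Then $Q$ tends to a limit smaller than $Q_0$, and $\dot\alpha$ tends to a negative constant. This is impossible. Thus $Q\to0$, and (3.10) yields $\alpha\to0$, because $\alpha\le1/\gamma<1$.

Near $(0,0)$,
$$
m\dot\alpha=-\alpha+O(\alpha^2+Q),\qquad m\dot Q/Q=-2+O(|\alpha|+Q).
$$
These relations give the stated decay. The derivative bounds follow by differentiating the system. ∎

### 3.4. Truncation and weights

Let $0<T\le\frac14$. Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Denote the solution (3.7) by a superscript $\circ$, and put $V^\circ=x\exp f^\circ$.

By Lemma 3.1, on $1\le x\le2$ the function $W^\circ$ and its $x$-derivatives are bounded uniformly in $t$ and $T$. By the equations, so are their first time derivatives. Choose a constant $v_\infty$ with $v_\infty x\ge V^\circ$ there, and set
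$$
\bar q=\chi(x)q^\circ,\qquad \bar p=\chi(x) p^\circ+(1-\chi(x))\frac{\gamma-1}{v_\infty x},\qquad \bar V=\chi(x) V^\circ+(1-\chi(x))v_\infty x .
$$
Then $\bar v:=\partial_x\bar V>0$. Together with $\bar f=\log(\bar V/x)$, this defines $\bar W$, which satisfies (3.2).

For $x\ge2$, $\bar W$ is the constant state $(\rho,u,e)=(1/v_\infty,0,1)$. It solves (3.3) with $\varepsilon=0$ up to a residual supported in $1\le x\le 2$, whose $x$-derivatives of all orders are uniformly bounded.

Let $L$ be smooth on $(0,\infty)$ with $L'>0$, $L(x)=x^{1/m}$ for $x\le1$, and $L(x)=\sqrt x$ for $x\ge2$. Define the local time scale and mass scale by
$$
\ell=T-t+(1-\chi(X))L(x),\qquad \Lambda=L^{-1}(\ell).
$$
Then $\ell\approx T-t+L(x)$ and $\Lambda\approx(T-t)^m+x$, and
$$
\ell\,|\partial_t\log\Lambda|+\sqrt\Lambda\,|\nabla\log\Lambda|\le C .
$$
For $X\le1$ we have exactly $\ell=T-t$ and $\Lambda=(T-t)^m$. Lemma 3.1 gives
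$$
\begin{gathered}
\bar p\approx\ell^{-2},\qquad \bar J\approx1,\qquad \bar v\approx\min\{\ell,1\}^{2/\gamma},\\
\ell\Lambda^{j/2}|\nabla^j\bar q|+\Lambda^{(j+1)/2}|\nabla^{j+1}(\bar\pi,\bar s,\bar f)|\le C_j\qquad(j\ge0).
\end{gathered}\tag{3.12}
$$
Since $m>c_0>c_0^2=2-2/\gamma$, it also follows that
$$
\Lambda\exp\bar z\approx\min\{\ell,1\}^{m+2/\gamma-2}\le1.\tag{3.13}
$$

## 4. The A-Priori Estimates

Fix $\sigma>0$ with $m(1+2\sigma)<1$. For the perturbation $\varphi=W-\bar W$, set
$$
I_j=\Lambda^j\langle S(W)\nabla^j\varphi,\nabla^j\varphi\rangle,\qquad d\mathfrak m=(\Lambda^{-2\sigma}+\Lambda^2)\Lambda^{-2}\,d\xi .
$$
For constants $\eta\in(0,1)$ and $M\ge1$ to be chosen, define the Lipschitz weight
$$
\Omega=\exp\Big(M\min\Big\{\frac{T-t}{L(x)},\,\eta^{-2/m}\Big\}\Big).
$$
It is constant on the *core* $\{X\le\eta^2\}$. With integers $d\ge1$ and $K=2d+5$, and constants $\theta_j>0$, put
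$$
\mathcal E=\sum_{j=0}^K\theta_j\int I_j\,\Omega\,d\mathfrak m,\qquad \mathcal G=\sum_{j=0}^K\int\frac{I_j}{\ell}\,d\mathfrak m .
$$
Let $g(t)\in\mathbb R^{3(d+1)}$ be the vector of Taylor coefficients in $X$ at $X=0$, up to order $d$, of $\big((T-t)\varphi_1,\varphi_2,\varphi_4\big)$.

**Theorem 4.1.** *There are choices of $d,\theta_j,\eta,M$ and a constant $C_*$ such that the following holds for all small $\delta>0$. Let $\varepsilon=T=\delta^2$. If a smooth radial solution of* (3.2)-(3.3) *has finite weighted norms of all orders and satisfies $\mathcal E\le\delta$, then*
$$
\frac{d\mathcal E}{dt}\le C_*\Big(1+\varepsilon(T-t)^{-m(1+2\sigma)}+|g|^2(T-t)^{-1-2\sigma m}\Big).\tag{4.1}
$$

Constants denoted by $C_*$ may depend on $d,\theta_j,\eta,M$. Constants $C$ and $C_j$ do not depend on $\eta$ or $M$. No constant depends on $\delta$.

Nonlinear terms are estimated on *blocks*: the ball $\{X\le2\}$ and the dyadic annuli outside it. On each block, $\ell$ and $\Lambda$ are comparable to constants. We rescale $\xi$ by $\sqrt\Lambda$, $q$ by $\ell^{-1}$, and $p$ by $\ell^{-2}$, and write $\|\varphi\|$ for the $H^K$ norm on the rescaled block.

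By (3.12), the rescaled background coefficients are bounded with all derivatives. Since $\Lambda^{-2\sigma}+\Lambda^2\ge1$, the assumption $\mathcal E\le\delta$ gives
$$
\|\varphi\|_{C^{K-3}}\le C_*\|\varphi\|\le C_*\sqrt\delta\quad\text{on every rescaled block.}\tag{4.2}
$$
As usual in a continuity argument, $\varphi$ is taken to be bounded, so that $S(W)$ and $S(\bar W)$ are comparable. The product, composition, and commutator inequalities in $H^K$ then hold on each block with uniform constants.

### 4.1. The hyperbolic terms

Set $\psi=z-\bar z=((\gamma-1)\varphi_2+\varphi_3)/\gamma$. By the choice of $S$, the right-hand side of (3.3) contributes the following term to $\frac d{dt}\int I_j\Omega\,d\mathfrak m$:
$$
\mathcal V_j=2\varepsilon\int\Lambda^j\Big(\frac1p\nabla^j\varphi_1\cdot\nabla^jF+\frac{J}{2(\gamma-1)}\nabla^j\psi\cdot\nabla^jH\Big)\Omega\,d\mathfrak m .
$$

**Lemma 4.1.** *For $0\le j\le K$,*
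$$
\begin{aligned}
\frac d{dt}\int I_j\Omega\,d\mathfrak m\le{}&\int(\Omega_t+c|\mathcal D\Omega|)I_j\,d\mathfrak m+\int\Big(\Theta_jI_j+C_j\sum_{i<j}I_i\Big)\frac{\Omega}{\ell}\,d\mathfrak m\\
&+\mathcal V_j+C_*\sqrt\delta\,\mathcal G+C_* .
\end{aligned}
$$
*Here $\Theta_j=C_j$ outside the core. In the core,*
$$
\Theta_j=C_0-(m-c_0)j+C_j\eta,\tag{4.3}
$$
*where $C_0$ is independent of $j$ and $K$.*

*Proof.* Subtracting the equations for $\bar W$ gives
$$
\varphi_t+A(W)\mathcal D\varphi=B\varphi+\mathcal Q(\varphi)+\mathcal R+\varepsilon(F,H,H,0).
$$
The matrix $B$ depends only on the background, $\mathcal Q$ is quadratic in $\varphi$ and contains no derivatives of it, and $\mathcal R$ is the residual. After rescaling, $\ell B$ and the coefficients of $\ell\mathcal Q$ are bounded with all derivatives.

Apply $\nabla^j$, using $\nabla^j\mathcal D=(\mathcal D+\frac j2)\nabla^j$. Pair the result with $2wS\nabla^j\varphi$, where
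$$
w=\Lambda^{j-2}(\Lambda^{-2\sigma}+\Lambda^2)\,\Omega .
$$
Since $\operatorname{div}(\xi/2)=2$ and $\Sigma$ is constant, the principal part and the time derivative of $w$ contribute
$$
\int\Big(w_t\langle S\nabla^j\varphi,\nabla^j\varphi\rangle+\big(\mathcal Dw+(2-j)w\big)\langle\Sigma\nabla^j\varphi,\nabla^j\varphi\rangle\Big)d\xi .
$$
By (3.4), the derivatives falling on $\Omega$ are bounded by the first term in the lemma. Outside the core, the rest is bounded by $C_j\int I_j\Omega\,\ell^{-1}d\mathfrak m$.

In the core we have
$$
\mathcal Dw=0,\qquad \frac{w_t}{w}\le\frac{C-mj}{T-t},\qquad c\le\frac{c_0+C_*\sqrt\delta}{T-t},
$$
the last by (3.9) and (4.2). This produces the term $-(m-c_0)j$ in (4.3).

The terms $S_t$ and $B\nabla^j\varphi$ contribute at most $C/\ell$ times $I_j$, with $C$ independent of $j$. For $S_t$ this follows from (3.3), (3.12), (3.13), and (4.2). The commutator $[\nabla^j,B]\varphi$ contains only derivatives of order less than $j$.

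In $[\nabla^j,A(\bar W)]\mathcal D\varphi$, each term with $j$ derivatives of $\varphi$ carries a factor $\xi$. Its rescaled size is therefore $O(\eta)$ in the core and $O(1)$ elsewhere. The other terms are of lower order, and we apply Young's inequality to them. In the core we do so with a small fixed parameter, so that only $C_j\sum_{i<j}I_i$ depends on $j$.

The terms $\nabla^j\mathcal Q$ and $[\nabla^j,A(W)-A(\bar W)]\mathcal D\varphi$ have rescaled $L^2$ norm at most $C_*\|\varphi\|^2/\ell$. By (4.2), they contribute $C_*\sqrt\delta\,\mathcal G$. Finally, $\mathcal R$ is supported in $1\le x\le2$, so it contributes at most $C_*\sqrt{\mathcal E}\le C_*$. ∎

### 4.2. The viscous and thermal terms

**Lemma 4.2.** *For $0\le j\le K$,*
$$
\mathcal V_j\le C_*\varepsilon\,\mathcal G+C_*\varepsilon(T-t)^{-m(1+2\sigma)} .
$$

*Proof.* On a block, write $\varepsilon\ell^2F=\nu\tilde F$ and $\varepsilon\ell H=\nu\tilde H$, where
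$$
\nu=\varepsilon\ell/\Lambda\le C\varepsilon .
$$
The last inequality uses $m<1$. By (3.12)-(3.13), $\tilde F$ and $\tilde H$ have uniformly bounded smooth coefficients in the rescaled variables. We work in these variables and drop the tildes.

Let $O_2$ denote a function whose $L^2$ norm on the block is at most $C_*(\|\varphi\|+\mathbf 1)$. Here $\mathbf 1=1$ if the block meets $\{x\le2\}$, and $\mathbf 1=0$ otherwise. This convention is consistent because $\bar q=1+\mathcal D\bar z=0$ for $x\geq2$. All integrations by parts are performed on $\mathbb R^4$. Derivatives of the weights are harmless, since $\sqrt\Lambda\,|\nabla w|\le C_*w$.

*Momentum equation.* Write
$$
F=\operatorname{div}\Big(\frac{\mu+\zeta}{2J}\nabla\varphi_1\Big)+F_1 .
$$
The remainder $F_1$ contains at most one derivative of $\varphi$, so $\nabla^iF_1=O_2$ for $i\le K-1$. Also
$$
\nabla^j\Big(\frac{\mu+\zeta}{2J}\nabla\varphi_1\Big)=\frac{\mu+\zeta}{2J}\nabla^{j+1}\varphi_1+O_2 .
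$$
Integrate by parts once in the divergence term, and once in the $F_1$ term if $j\ge1$. The resulting integrand is at most
$$
-C^{-1}|\nabla^{j+1}\varphi_1|^2+|O_2|^2 .\tag{4.4}
$$

*Viscous heating.* We have $\nabla^jH_1=O(|\nabla^{j+1}\varphi_1|)+O_2$. Since $\nabla^j\psi=O_2$, this contribution is absorbed by (4.4), up to $|O_2|^2$.

*Heat conduction.* The formula for $k$ gives $|\xi||\nabla k|\le Ck$. Leibniz' rule therefore yields
$$
\nabla^jH_2=k\,\mathcal D\nabla^jZ+O(k|\nabla^jZ|)+O_2,\qquad \nabla^jZ=J^{-1}\mathcal D\nabla^j\psi+O_2 .
$$
Pair the first expression with $\nabla^j\psi$, and integrate by parts in $\mathcal D$. The integrand is then at most
$$
-C^{-1}k\,|\mathcal D\nabla^j\psi|^2+|O_2|^2 .
$$

Discard the negative terms, restore the factor $\nu/\ell=\varepsilon/\Lambda$, and sum over the blocks. The terms containing $\|\varphi\|^2$ give $C_*\varepsilon\mathcal G$. The others give at most
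$$
C_*\varepsilon\int_{\{x\le C\}}\Lambda^{-1}d\mathfrak m\le C_*\varepsilon(T-t)^{-m(1+2\sigma)} .\qquad∎
$$

### 4.3. Proof of Theorem 4.1

We choose the constants in four steps.

**1. Choice of $d$ and $\theta_j$.** By (3.6), we can take $j_0=2d+1$ so large that $C_0-(m-c_0)j_0\le-3$. Set $\theta_j=1$ for $j\le j_0$. For $j>j_0$, let $\theta_j$ decrease so quickly that
$$
\sum_{j>i}\theta_jC_j\le\theta_i\qquad\text{for }j_0\le i<K .
$$
If $C_j\eta\le1$ for all $j\le K$, then in the core
$$
\sum_{j=0}^K\theta_j\Big(\Theta_jI_j+C_j\sum_{i<j}I_i\Big)\le-\sum_{j\ge j_0}\theta_jI_j+C\sum_{j<j_0}I_j .\tag{4.5}
$$

**2. Choice of $\eta$.** Let $\mathcal T\phi$ be the Taylor polynomial of degree $j_0-1$ at the origin of a function $\phi$ on $\mathbb R^4$. The operator $\mathcal T$ is bounded on $H^K(B_1)$ and reproduces polynomials of that degree. Poincaré's inequality and scaling give
$$
\|\phi-\mathcal T\phi\|_{H^{j_0-1}(B_\eta)}\le C\eta\sum_{j=j_0}^K\|\nabla^j\phi\|_{L^2(B_\eta)} .
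$$
Apply this to the rescaled perturbation in the variable $\xi/(T-t)^{m/2}$. Its Taylor polynomial is bounded by $C|g|$. For the component $\varphi_3$, this follows from the identity $s=\pi+\gamma f+\gamma\log(1+\mathcal Df)$. Hence
$$
\sum_{j<j_0}\int_{\rm core}I_j\,d\mathfrak m\le C\eta^2\sum_{j\ge j_0}\int_{\rm core}I_j\,d\mathfrak m+C|g|^2(T-t)^{-2\sigma m}.
$$
Both $\Omega$ and $\ell$ are constant in space on the core. For $\eta$ small, (4.5) therefore bounds the core contribution by
$$
-C_*^{-1}\sum_{j=0}^K\int_{\rm core}\frac{I_j}{\ell}\,d\mathfrak m+C_*|g|^2(T-t)^{-1-2\sigma m}.
$$

**3. Choice of $M$.** Outside the core,
$$
\Omega_t+c|\mathcal D\Omega|=-\frac{M\Omega}{L}\big(1-c\,(T-t)\,\mathcal D\log L\big).
$$
For $x\le1$, we have $c(T-t)\mathcal D\log L\le(c_0+C_*\sqrt\delta)/m$. For $x\ge1$, the same quantity is at most $CT$. Since $L\le C\ell$, it follows that, for small $\delta$,
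$$
\Omega_t+c|\mathcal D\Omega|\le-C^{-1}M\,\Omega/\ell .
$$
We choose $M$ so large that this term dominates all the terms $\Theta_jI_j+C_j\sum_{i<j}I_i$ outside the core.

**4. Choice of $\delta$.** Lemmas 4.1 and 4.2 now give
$$
\begin{aligned}
\frac{d\mathcal E}{dt}\le{}&\big(-C_*^{-1}+C_*\sqrt\delta+C_*\varepsilon\big)\mathcal G\\
&+C_*\Big(1+\varepsilon(T-t)^{-m(1+2\sigma)}+|g|^2(T-t)^{-1-2\sigma m}\Big).
\end{aligned}
$$
For small $\delta$ the first term is nonpositive, which proves (4.1). ∎

### 4.4. The Taylor coefficients

**Lemma 4.3.** *Let $\tau=-\log(T-t)$. There is a constant matrix $\mathcal A$ such that, under the hypotheses of Theorem* 4.1,
$$
\Big|\frac{dg}{d\tau}-\mathcal Ag\Big|\le C_*\big(|g|^2+\varepsilon(T-t)^{1-m}\big).\tag{4.6}
$$

*Proof.* Regard
$$
\hat q=(T-t)q,\qquad \hat\pi=\pi+2\log(T-t),\qquad \hat f=f-\tfrac2\gamma\log(T-t)
$$
as functions of $(X,\tau)$. By (3.2)-(3.3),
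$$
\begin{aligned}
(\partial_\tau+m\mathcal D)\hat q+\hat q+\hat q^2+(1+\mathcal D)\exp\hat\pi&=\varepsilon(T-t)^2F,\\
(\partial_\tau+m\mathcal D)\hat\pi+2+2\gamma\hat q+\frac{2\gamma\,\mathcal D\hat q}{1+\mathcal D\hat f}&=\varepsilon(T-t)H,\\
(\partial_\tau+m\mathcal D)\hat f-\frac2\gamma-2\hat q&=0 .
\end{aligned}
$$
The operator $\mathcal D=X\partial_X$ preserves orders of vanishing. The left-hand sides therefore define a closed, smooth, autonomous system for the Taylor coefficients up to order $d$. The coefficients of the profile (3.7) form an equilibrium, and we let $\mathcal A$ be the linearization there.

The Taylor coefficients of the right-hand sides involve at most $2d+2=K-3$ derivatives in $\xi$. By (4.2) and (3.13), they are bounded by $C_*\nu=C_*\varepsilon(T-t)^{1-m}$. ∎

## 5. Construction of the Imploding Solutions

**1. Initial data.** Choose $\omega\in(\sigma m,1-m)$ such that $\mathcal A+\omega$ has no purely imaginary eigenvalue. Write
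$$
(T-t)^{-\omega}g=g_++g_-
$$
according to its unstable and stable subspaces. Equip these subspaces with Euclidean norms in which $\mathcal A+\omega$ is strictly expanding and strictly contracting, respectively.

For $\beta$ in the closed ball $\mathcal B$ of radius $\delta$ in the unstable subspace, write $T^\omega\beta=(g_0,\dots,g_d)$ with $g_i\in\mathbb R^3$. Prescribe
$$
(Tq,\pi,f)\big|_{t=0}=(T\bar q,\bar\pi,\bar f)\big|_{t=0}+\chi(X)\sum_{i=0}^dg_iX^i,
$$
and determine $s$ from (3.2). Then $g_+(0)=\beta$ and $g_-(0)=0$. Since $\omega>\sigma m$, we also have $\mathcal E(0)\le C_*\delta^2$.

**2. The continuity argument.** Lemma A.1 provides a local solution. Let $t_\beta\le T$ be the largest time up to which it exists and satisfies
$$
\mathcal E\le\delta,\qquad |g_+|\le\delta,\qquad |g_-|\le\delta .
$$
We integrate (4.1), using $\varepsilon=T=\delta^2$, $m(1+2\sigma)<1$, and $\omega>\sigma m$. This gives
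$$
\mathcal E\le C_*\delta^2<\delta/2\qquad\text{on }[0,t_\beta).
$$
By (4.6) and $\omega<1-m$,
$$
\frac d{d\tau}|g_+|\ge C_*^{-1}|g_+|-C_*\delta^2,\qquad \frac d{d\tau}|g_-|\le-C_*^{-1}|g_-|+C_*\delta^2 .
$$
Thus $|g_-|\le C_*\delta^2<\delta/2$.

If $t_\beta<T$, the solution continues beyond $t_\beta$ by Lemma A.1. In that case $|g_+(t_\beta)|=\delta$, and $|g_+|$ has a strictly positive derivative at $t_\beta$.

Suppose that $t_\beta<T$ for all $\beta\in\mathcal B$. By this transversality and continuous dependence, the map $\beta\mapsto g_+(t_\beta)$ is continuous from $\mathcal B$ to $\partial\mathcal B$. It is the identity on $\partial\mathcal B$, where $t_\beta=0$. This contradicts Brouwer's theorem. Hence $t_\beta=T$ for some $\beta$. If the unstable subspace is trivial, this conclusion is immediate.

**3. Proof of Theorem 2.1.** For this $\beta$, §3.2 gives a smooth Eulerian solution on $[0,T)$. Its data are constant outside a disc, its density is positive, and $e=x\exp z$ vanishes exactly at the origin. The weight $\Lambda^2$ in $d\mathfrak m$ and Lemma A.1 give the $H^k$ regularity relative to the far-field state.

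Since $g(t)\to0$ as $t\nearrow T$,
$$
(T-t)^{2/\gamma}\rho(0,t)=\exp(-\hat f(0,\tau))\to1,
$$
$$
(T-t)\operatorname{div}\boldsymbol U(0,t)=2\hat q(0,\tau)\to-\frac2\gamma .
$$
By (3.12) and (4.2), at all points,
$$
v\approx\min\{\ell,1\}^{2/\gamma},\qquad r^2\approx xv,\qquad e\approx\frac{r^2}{\ell^2},\qquad |u|\le\frac{Cr}{\ell}.\tag{5.1}
$$
Set $h=\frac m2+\frac1\gamma$. Then $1<h<\frac12+\frac1\gamma$, because $2-2/\gamma<m<1$.

Consider a bounded range of $x$. If $X\ge1$, then $r\approx\ell^h$. If $X\le1$, then $r\le C(T-t)^h$. In both cases $\ell\approx T-t+r^{1/h}$, so (5.1) gives the estimates in (ii). The bounds in (iii) follow from (5.1) and (3.13).

Finally, apply (3.1) with $A=v_\infty$. This restores the original transport coefficients, makes the far-field density equal to $1$, and gives $T_*=T/(v_\infty\varepsilon)$. ∎

## Appendix A. Local Solvability

Fix $T_1<T$. On $[0,T_1]$ we have $\Lambda\approx1+x$ and $\ell\approx\sqrt{1+x}$, with constants depending on $T_1$. The quantity $\sum_{j\le n}\int I_j\,d\mathfrak m$, with $S$ evaluated at $\bar W$, is therefore equivalent to the square of a time-independent weighted Sobolev norm. We denote this norm by $\|\varphi\|_n$.

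**Lemma A.1.** *Let $\delta$ be small. Radial data with $\|\varphi\|_n<\infty$ for all $n$ and $\mathcal E<\delta$ generate a unique local solution of* (3.3) *that is continuous in time in all these norms. The solution can be continued within $[0,T_1]$ as long as $\mathcal E\le\delta$, and it depends continuously on the data.*

*Proof.* Add $\varepsilon'(1+x)\Delta\varphi$, with $\varepsilon'>0$, to the equation for $\varphi$. The original second-order part is symmetric and nonnegative with respect to $S$. The regularized system is thus a uniformly parabolic quasilinear system for the metric $(1+x)^{-1}|d\xi|^2$, which has bounded geometry. It has a local smooth solution in the weighted spaces, and this solution is radial by uniqueness.

The computations in Lemmas 4.1 and 4.2 do not use (3.2), and they apply at every order $n\geq K$. By the tame product and commutator inequalities, the corresponding energy $\mathcal E_n\approx\|\varphi\|_n^2$ satisfies
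$$
\frac d{dt}\mathcal E_n\le C(n,T_1)(1+\mathcal E_n)
$$
as long as $\mathcal E\le2\delta$. After one integration by parts, the added term contributes at most $C\varepsilon'\mathcal E_n$. The existence time and all these bounds are therefore uniform for $\varepsilon'\le1$. Letting $\varepsilon'\to0$ gives existence, persistence of regularity, and the continuation statement.

For the difference of two solutions, the same computation at order zero gives a Gronwall inequality in $\|\cdot\|_0$. Terms in $F$ and $H_2$ with a derivative on the difference of the coefficients are integrated by parts and absorbed, as in Lemma 4.2. This proves uniqueness. Interpolation with the higher-order bounds gives continuous dependence in every norm. ∎

## References

[1] T. Buckmaster, G. Cao-Labora, and J. Gómez-Serrano, Smooth imploding solutions for 3D compressible fluids, *Forum Math. Pi* 13 (2025).

[2] G.-Q. G. Chen, Y. Huang, and S. Zhu, Global spherically symmetric solutions of the multidimensional full compressible Navier-Stokes equations with large data, arXiv:2208.05094.

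[3] G.-Q. G. Chen, L. Liu, and S. Zhu, Development of implosions of solutions to the three-dimensional degenerate compressible Navier-Stokes equations, arXiv:2603.10141.

[4] G.-Q. G. Chen, J. Zhang, and S. Zhu, Global regular solutions of the degenerate compressible Navier-Stokes equations with large initial data of spherical symmetry, arXiv:2512.18545.

[5] J. Chen, S. Shkoller, and V. Vicol, Smooth and stable Euler implosions, arXiv:2605.00808.

[6] Y. Gu and X. Huang, Implosion for the three-dimensional full compressible Navier-Stokes equations, arXiv:2612.07259.

[7] D. Hoff, Spherically symmetric solutions of the Navier-Stokes equations for compressible, isothermal flow with large, discontinuous initial data, *Indiana Univ. Math. J.* 41 (1992).

[8] D. Hoff and H. K. Jenssen, Symmetric nonbarotropic flows with large data and forces, *Arch. Ration. Mech. Anal.* 173 (2004).

[9] A. V. Kazhikhov and V. V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, *J. Appl. Math. Mech.* 41 (1977).

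[10] R. E. Kidder, Theory of homogeneous isentropic compression and its application to laser fusion, *Nucl. Fusion* 14 (1974).

[11] Q. Lei and X. Song, Global existence and large-time behavior of strong solutions to the two-dimensional full compressible Navier-Stokes equations with degenerate heat conductivity and large initial data, arXiv:2611.33110.

[12] Z. Luo and Z. Xin, Global well-posedness and blowup behavior of classical solutions with large oscillations and vacuum to the two-dimensional isentropic compressible Navier-Stokes equations, *Commun. Math. Sci.* 10 (2012).

[13] F. Merle, P. Raphaël, I. Rodnianski, and J. Szeftel, On the implosion of a compressible fluid I, II, *Ann. of Math.* 196 (2022).

[14] F. Shao, D. Wei, S. Wang, and Z. Zhang, Blow-up of the 3-D compressible Navier-Stokes equations for monatomic gases, preprint (2025).

[15] V. A. Vaigant and A. V. Kazhikhov, On existence of global solutions to the two-dimensional Navier-Stokes equations for a compressible viscous fluid, *Siberian Math. J.* 36 (1995).

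[16] Z. Xin, Blowup of smooth solutions to the compressible Navier-Stokes equation with compact density, *Comm. Pure Appl. Math.* 51 (1998).

[17] Z. Xin and W. Yan, On blowup of classical solutions to the compressible Navier-Stokes equations, *Comm. Math. Phys.* 321 (2013).
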